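\documentclass[a4paper,leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thmIntr}{Theorem}
\renewcommand{\thethmIntr}{\Alph{thmIntr}}
\newtheorem{corIntr}[thmIntr]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{setup}[lem]{Set-up}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Stab}{Stab}
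\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\id}{id}

\title{The Beauville--Voisin relation with integral coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Beauville--Voisin decomposition of the small diagonal of a projective $K3$ surface holds in the integral Chow group after multiplication by $24$, in every degree and every characteristic. The proof replaces the multiplication maps of an elliptic $K3$ surface by self-correspondences whose degree is prime to any given prime. We construct these by wall-crossing from a Hilbert scheme of points.
\end{abstract}

\maketitle

\section*{Introduction}

We show that a single integer, independent of the surface, clears the denominators in the theorem of Beauville and Voisin on the small diagonal of a $K3$ surface.

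Let $X$ be a projective $K3$ surface, and let $o\in\CH_0(X)$ be the class of a point lying on a rational curve. On $X^3$, write $o_i=\pr_i^*o$, and let $\Delta_{ij}$ and $\Delta_{123}$ be the classes of the diagonals. The modified diagonal in the sense of Gross and Schoen \cite{GS} is
\[
\Gamma_X=\Delta_{123}-\sum_{\rm cyc}\Delta_{12}\,o_3+\sum_{\rm cyc}o_1o_2\ \in\CH^4(X^3),
\]
where the sums run over the cyclic permutations of the factors. Beauville and Voisin \cite{BV} proved that $\Gamma_X$ is torsion. This relation underlies much of what is known about Chow rings of powers of $X$ and of the associated hyper-K\"ahler varieties. Our first result is its integral form.

\begin{thmIntr}\label{A}
Let $X$ be a projective $K3$ surface over an algebraically closed field. Then $24\,\Gamma_X=0$. Equivalently,
\[
24\,\Delta_{123}=\sum_{\rm cyc}\Delta_{12}\cdot\pr_3^*c_2(X)-\sum_{\rm cyc}\Delta_{12}^2\qquad\text{in }\CH^4(X^3).
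\]
\end{thmIntr}

The proof in \cite{BV} uses a covering family of elliptic curves, and Bazhov \cite{Baz} gave another using a different auxiliary correspondence. Both work with rational coefficients. The order of $\Gamma_X$ was recently studied by Moretti \cite{Mo}, whose paper is our starting point. For $X$ of Picard rank one he constructs a double plane dominating $X$ with some degree $N$, and deduces that $2N\,\Gamma_X=0$. The number $N$ depends on the degree of $X$, in general through a Pell equation. By comparing two such constructions he obtains $2\,\Gamma_X=0$ for a sparse infinite set of degrees, and he asks whether the relation always holds over $\bZ[\frac12]$. To our knowledge no bound independent of the degree was known, even on the primes dividing the order. Theorem~\ref{A} also confirms his expectation that this order cannot detect growth of the degree of irrationality.

Under congruence conditions the constant improves.

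\begin{thmIntr}\label{B}
Let $X$ be as in Theorem~\ref{A}.
\begin{enumerate}
\item If $X$ has a divisor with self-intersection $\equiv2\pmod 6$, then $8\,\Gamma_X=0$.
\item If $X$ has a divisor with self-intersection $\equiv2\pmod{16}$, then $6\,\Gamma_X=0$.
\end{enumerate}
In particular $2\,\Gamma_X=0$ for all polarized $K3$ surfaces of degree $\equiv2\pmod{48}$.
\end{thmIntr}

Thus Moretti's question has a positive answer in one third of all degrees, and whenever the intersection form on $\Pic(X)/3$ has rank at least two. In the other cases Theorem~\ref{A} reduces it to the prime $3$, which we do not settle. We also do not know whether $\Gamma_X$ is ever nonzero.

As a consequence we obtain an integral version of a theorem of Voisin \cite{Vo08} on powers of $X$.

\begin{corIntr}\label{C}
Let $X$ be a complex projective $K3$ surface whose transcendental lattice has rank $t$, and let $m\le 2t+1$. Consider an integral polynomial in the pull-backs to $X^m$ of $o$, of divisors on $X$ and of the diagonal. If it vanishes in cohomology, then it is killed by $24$ in $\CH^*(X^m)$.
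\end{corIntr}

These results come from a substitute for the multiplication maps of an elliptic $K3$ surface. Let $X$ be complex. For a field $F\supset\bC$ put
\[
A(F)=\CH_0(X_F)/\CH_0(X).
\]
Let $x\in X(\bC(X))$ be the generic point, and let $\lambda$ be a nonzero integer. A \emph{$\lambda$-correspondence of degree $N$} is a field extension $F/\bC(X)$ of degree $N$ together with a point $y\in X(F)$ such that
\[
[y]=\lambda[x]\qquad\text{in }A(F).
\]
These are $K$-correspondences in the sense of Voisin \cite{Vo04}. If $X$ is elliptic with a section, fibrewise multiplication by $\lambda$ gives one of degree $1$. Moretti's double planes give $(-1)$-correspondences. Extending his calculation, we show that a $\lambda$-correspondence of degree $N$ forces $N\lambda(\lambda-1)\,\Gamma_X=0$. The difficulty is to control $N$, and this is done by our main result.

\begin{thmIntr}\label{D}
Let $X$ be a complex $K3$ surface with $\Pic(X)=\bZ L$ and $L^2=2d>0$. Let $r$ be a positive integer such that $-d$ is an invertible square modulo $r$. Then for every prime $p\nmid r$ there is an $r^2$-correspondence of degree prime to $p$.
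\end{thmIntr}

The number $24$ then appears as the greatest common divisor of the numbers $r^2-1$.

The idea of the proof is as follows. The hypothesis on $r$ provides spherical objects of rank $r$. Twisting by one of them and then by $\cO_X$ turns the skyscraper sheaves $\cO_y$ into objects whose Mukai vector can be made $p$-adically close to that of a sheaf of length $r^2$. Up to a shift and a constant, their second Chern class is still that of $y$. After a sequence of wall-crossings, these objects become the base of a Brill--Noether locus in a birational model of a Hilbert scheme $X^{[n]}$. We intersect this locus with the family of subschemes which have length $r^2$ at $x$ and are otherwise supported on a rational curve. Every intersection point gives an $r^2$-correspondence. The intersection number is an explicit tautological integral, and we make it prime to $p$ by choosing the multiplicity of the rational curve.

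The use of second Chern classes of stable objects to study $\CH_0(X)$ goes back to Huybrechts, O'Grady and Shen--Yin--Zhao \cite{Hu10,OG,SYZ}. The device of moving points of a zero-cycle onto a rational curve appears in \cite{OG,Vo15}. The wall-crossing step rests on work of Bayer--Macr\`i, Markman and Namikawa.

Section~\ref{sec1} contains the wall-crossing statements and the intersection number, and Section~\ref{sec2} proves Theorem~\ref{D}. Section~\ref{sec3} works out three further examples. Section~\ref{sec4} deduces the results on Chow groups.

\section{Wall-crossing for the Hilbert scheme}\label{sec1}

Until Section~\ref{sec4}, $X$ is a complex $K3$ surface with $\Pic(X)=\bZ L$, where $L$ is ample and $L^2=2d$. We fix an integral rational curve $R\in|L|$; see \cite[Ch.~13, Thm.~1.1]{Hu16}. For stability conditions we refer to \cite{Br,BM1,BM2}. All of them lie in Bridgeland's component $\Stab^\dagger(X)$, which is preserved by autoequivalences \cite{BB}.

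\subsection{The lattice}

The algebraic Mukai lattice consists of the vectors $(r,cL,s)$, with pairing
\[
\langle(r,cL,s),(r',c'L,s')\rangle=2dcc'-rs'-r's .
\]
It has signature $(2,1)$. Every vector $\delta$ with $\delta^2=-2$ is the Mukai vector of a spherical object, and the associated twist acts by $u\mapsto u+\langle u,\delta\rangle\delta$.

For $F\supset\bC$ and $E\in D^b(X_F)$, let $z(E)\in A(F)$ be the class of $c_2(E)$. Products of divisors vanish in $A(F)$, so $z$ is additive on $K_0(X_F)$. It vanishes on objects defined over $\bC$. It is therefore invariant under spherical twists, and it is also invariant under tensoring by $L$. For a point $y\in X(F)$ and a finite subscheme $\xi\subset X_F$ we have
\[
z(\cO_y)=-[y],\qquad z(\cI_\xi)=[\xi].
\]

We call a Mukai vector $w$ \emph{admissible of sign $\epsilon\in\{\pm1\}$} if $w=-\epsilon\,\Psi_*(0,0,1)$ for some $\Psi$ in the group generated by spherical twists and by tensoring with $L$. Such a vector is primitive and isotropic.

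\begin{setup}\label{setup}
Let $\delta=(b,cL,s)$ satisfy $\delta^2=-2$, and let $w$ be admissible of sign $\epsilon$. Assume that $n=\langle\delta,w\rangle\ge3$ and that $v=\delta+w$ has rank one. Write $c_1(v)=aL$ and put $k=ab-c$.
\end{setup}

Then $v^2=2n-2$ and $\langle\delta,v\rangle=n-2$. For generic $\sigma$, the moduli space $M_\sigma=M_\sigma(v)$ is a projective hyper-K\"ahler manifold of dimension $2n$. It carries a universal object $\cE_\sigma$, because $v$ has rank one. In the Gieseker chamber it is $X^{[n]}$, parametrizing the sheaves $\cI_\xi\otimes L^a$. Taking any object $S$ with Mukai vector $\delta$, we set
\[
\beta_\sigma=c_{n-1}\bigl(-\RHom(S,\cE_\sigma)\bigr)\in H^{2n-2}(M_\sigma,\bQ).
\]
The $K$-class in parentheses has rank $n-2$. Hence $\beta_\sigma$ is unchanged if $\ch(\cE_\sigma)$ is multiplied by the exponential of a class in $H^2(M_\sigma,\bQ)$.

\subsection{Crossing a wall}

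Let $\sigma_0$ be a general point of a wall for $v$, and let $\sigma_\pm$ lie in the two adjacent chambers. Write $M_\pm$, $\cE_\pm$, $\beta_\pm$ for the corresponding data, and $\theta_\pm\colon v^\perp\to H^2(M_\pm,\bZ)$ for the Mukai isometries. The $\sigma_0$-semistable objects of class $v$ have a proper good moduli space $\overline M$, whose geometric points are the $S$-equivalence classes \cite[\S7]{AHLH}. We use three known results.

\smallskip
(i) \emph{Contractions} (\cite[Thm.~1.4]{BM1}, \cite[Thm.~1.1, Lem.~10.1]{BM2}). There are birational morphisms $\pi_\pm\colon M_\pm\to Y$ to a normal projective variety, contracting exactly the curves of $S$-equivalent objects. If no divisor is contracted, then $\pi_-^{-1}\pi_+$ identifies $\theta_+$ with $\theta_-$. Otherwise $\pi_-^{-1}\pi_+$ is an isomorphism, under which $\theta_+$ and $\theta_-$ differ by the reflection in the contracted divisor. By its construction in \cite[\S\S6--8]{BM2}, the map $\pi_-^{-1}\pi_+$ preserves the Jordan--H\"older factors of a general object. Hence the two maps $M_\pm\to\overline M$ factor through the same map $Y\to\overline M$.

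\smallskip
(ii) \emph{Deformations} (\cite[Thm.~2.2]{Na}, \cite{Ma10}). The morphisms $\pi_\pm$ extend to the Kuranishi families, over finite surjective maps $\Def(M_\pm)\to\Def(Y)$, and they are isomorphisms on general fibres. The cover $\Def(M_+)\to\Def(Y)$ is Galois. Its group acts on $H^2(M_+,\bZ)$ as the group generated by the reflections in the contracted divisors.

\smallskip
(iii) \emph{Monodromy} (\cite[Thms.~1.2, 1.6 and 3.10]{Ma08}; see also \cite[\S2]{Ob}). There is a parallel transport operator $\gamma\colon H^*(M_-,\bQ)\to H^*(M_+,\bQ)$ such that $\gamma\otimes\id$ sends $\ch(\cE_-)$ to $\ch(\cE_+)e^{\mu}$, for some $\mu\in H^2(M_+,\bQ)$. Moreover, a parallel transport operator between manifolds of $K3^{[n]}$ type is determined by its action on $H^2$. This follows from the global Torelli theorem and the faithfulness of the action of automorphisms on $H^2$; see \cite{Ma21}.

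\smallskip
Markman states (iii) for moduli of sheaves. It applies here because a derived equivalence identifies each $M_\sigma$ with a moduli space of stable sheaves on a $K3$ surface. Indeed, following \cite{MYY} and \cite[\S7]{BM1}, one moves $\sigma$ inside its chamber until the central charge of $v$ is aligned with that of a primitive isotropic vector, and applies the associated Fourier--Mukai transform. No Brauer class is needed. The isotropic vectors $(e^2,efL,f^2d)$ with $\gcd(e,fd)=1$ have divisibility one, and their directions are dense in the real isotropic conic.

\begin{prop}\label{wall}
There is a $2n$-dimensional cycle $C$ on $M_+\times M_-$, with integer coefficients, such that:
\begin{enumerate}
\item $C^*\beta_-=\beta_+$;
\item $z(E_+)=z(E_-)$ in $A(F)$ for every field $F\supset\bC$ and every $F$-point $(E_+,E_-)$ of the support of $C$.
\end{enumerate}
\end{prop}

\begin{proof}
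Take a general disc through the origin of $\Def(Y)$. After a ramified base change it lifts to both $\Def(M_+)$ and $\Def(M_-)$. If a divisor is contracted, identify $M_+$ with $M_-$ and choose the two lifts to differ by the Galois involution. The two resulting families map to the same deformation of $Y$, and so they are isomorphic over the punctured disc. Let $C$ be the limit of the graphs of these isomorphisms. It is supported on $M_+\times_YM_-$, and $C^*$ is a parallel transport operator.

We claim that $C^*\theta_-=\theta_+$. If no divisor is contracted, then $C$ is the graph of $\pi_-^{-1}\pi_+$ plus components whose images in both factors have codimension at least two. These components act by zero on $H^2$, so the claim follows from (i). If a divisor is contracted, then $C^*$ acts on $H^2$ as the reflection by (ii), and the claim again follows from (i). Thus $C^*$ and $\gamma$ agree on $H^2$. By (iii) they are equal, which gives (1).

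For (2), recall that $\sigma_0$ extends to $X_F$ and that semistability can be tested over $\overline F$ \cite[Thm.~14.17]{BLMNPS}. The objects $E_\pm$ lie in the finite length category of semistable objects of a given phase over $F$. By (i) they have the same image in $\overline M$, hence the same Jordan--H\"older factors over $\overline F$. A simple object over $F$ becomes semisimple over $\overline F$, since its socle is Galois invariant. Two non-isomorphic simple objects acquire no common factor, since $\Hom$ commutes with field extension. So $E_+$ and $E_-$ have the same Jordan--H\"older factors over $F$, and the same class in $K_0(X_F)$.
\end{proof}

It matters that (2) holds over $F$ itself. A further field extension would destroy our control of degrees.

\subsection{The Brill--Noether wall}

\begin{lem}\label{BN}
There are a generic stability condition $\sigma$ and a map of vector bundles $K^0\to K^1$ on $M_\sigma$ with the following properties:
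\begin{enumerate}
\item $K^1-K^0$ has rank $n-2$, and $c_{n-1}(K^1-K^0)=\beta_\sigma$;
\item if the map is not injective at a point $E\in M_\sigma(F)$, then $z(E)=\epsilon[y]$ for some $y\in X(F)$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix an irrational $\tau>0$. The vector $\delta-\tau w$ has negative square, and its real span contains no nonzero lattice vector. By \cite[Thm.~1.1]{Br} it spans the kernel of the central charge $Z$ of some $\sigma_0\in\Stab^\dagger(X)$. Then $Z(\delta)$, $Z(w)$ and $Z(v)$ lie on one ray. The Mukai vectors with central charge in $\bR Z(v)$ form the saturation $H$ of $\bZ\delta+\bZ w$.

The only vectors of square $-2$ in $H$ are $\pm\delta$. Indeed, the product of the reflections in two such vectors preserves the line $\bQ w$, so it is $\pm\id$ on $H$. It is not $-\id$, because a hyperbolic plane has no two orthogonal negative vectors.

A vector $e\delta+fw$ has square $2e(fn-e)$. If this is non-negative, then $e$ and $f$ are both $\ge0$ or both $\le0$. So every $\sigma_0$-stable object with the phase of $v$ has its class in the cone spanned by $\delta$ and $w$. Both generators are primitive and extremal. Hence every $\sigma_0$-semistable object of class $\delta$ or $w$ is stable. Semistable objects of class $\delta$ exist for generic stability conditions, hence also for $\sigma_0$. Let $S$ be one, with the same phase as $v$.

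Choose a generic $\sigma$ near $\sigma_0$ for which $S$ has smaller phase than $v$. Every $E\in M_\sigma$ is $\sigma_0$-semistable, and $\Ext^2(S,E)=\Hom(E,S)^\vee=0$. Thus $\RHom(S,\cE_\sigma)$ is represented by a two-term complex of vector bundles $K^0\to K^1$. This gives (1).

At a point $E$ as in (2) there is a nonzero map $S_F\to E$. Since $S$ is $\sigma_0$-stable, its cone $W$ is $\sigma_0$-semistable of class $w$. Hence $W$ is geometrically stable, and $z(E)=z(W)$.

Write $w=-\epsilon\Psi_*(0,0,1)$. By the proof of \cite[Prop.~13.2]{Br}, there is a product $\Phi$ of even powers of spherical twists such that all skyscraper sheaves are semistable for $\Phi\Psi^{-1}(\sigma_0)$. As $\Phi$ acts trivially on cohomology, they are stable by what we proved above. By \cite[Lem.~10.1]{Br} they are then, up to shift, the only stable objects of their class. Consequently $\Phi\Psi^{-1}(W)\simeq\cO_y[i]$ for some $y\in X(F)$. Comparing Mukai vectors gives $(-1)^i=-\epsilon$, and therefore $z(W)=\epsilon[y]$.
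\end{proof}

\subsection{The incidence calculation}

Write $n=j+\ell$ with $j,\ell\ge1$, and fix $m\ge1$. Let $H_j$ be the reduced Hilbert scheme of length $j$ subschemes supported at the point $x\in X(\bC(X))$. It has dimension $j-1$ over $\bC(X)$. The Hilbert scheme $(mR)^{[\ell]}\subset X^{[\ell]}$ of the divisor $mR$ is the zero scheme of a section of the rank $\ell$ bundle $(L^m)^{[\ell]}$. It therefore carries a localized top Chern class of dimension $\ell$.

Let $\alpha$ be the product of $[H_j]$ with this class. It is a cycle class of dimension $n-1$ on the proper $\bC(X)$-scheme
\[
T=H_j\times(mR)^{[\ell]} .
\]
Since $x\notin R$, taking unions gives a morphism from $T$ to $X^{[n]}$. Every closed point of $R_F$ lifts to the normalization $\bP^1_F$ without extension of its residue field. So zero-cycles on $R_F$ vanish in $A(F)$, and
\begin{equation}\label{start}
z(\cI_\xi\otimes L^a)=j[x]\qquad\text{for all }F\supset\bC(X)\text{ and }\xi\in T(F).
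\end{equation}

\begin{lem}\label{count}
On $X^{[n]}$ we have $\deg(\beta\cap\alpha)=J_j(b)\,I(m)$. Here $J_j$ is an integer-valued polynomial depending only on $j$, which satisfies
\[
J_j(1)=1,\qquad J_1(b)=1,\qquad J_2(b)=b .
\]
With $h=dm^2+1$, the number $I(m)$ is the coefficient of $\eta^\ell$ in
\begin{equation}\label{series}
(1-\eta)^{\,b(\ell-1)+(b-1)h-2dkm}\,\bigl(1+(b-1)\eta\bigr)^{h}.
\end{equation}
\end{lem}

\begin{proof}
The class $V=S^\vee\otimes L^a\in K_0(X)$ has rank $b$ and first Chern class $kL$, and $\beta=c_{n-1}(V^{[n]})$. On $T$ the class $V^{[n]}$ is the sum of $V^{[j]}$ and $V^{[\ell]}$. So the degree is a product of two integrals.

The first is
\[
J_j(b)=\int_{H_j}c(\cO^{[j]})^b,
\]
because $V$ is trivial near $x$. This is a polynomial in $b$. To compute $J_j(1)$, take local coordinates $t_1,t_2$ at $x$. The section $t_1$ of $\cO^{[j]}/\cO$ vanishes on $H_j$ only at the ideal $(t_1,t_2^j)$. Nearby ideals are $(t_1-\sum_{0<i<j}a_it_2^i,\,t_2^j)$, and in this chart the section is $(a_1,\dots,a_{j-1})$. The zero is transverse, so $J_j(1)=1$. The formulas for $J_1$ and $J_2$ follow.

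In the second integral we may replace $mR$ by a smooth curve $B\in|mL|$. It has genus $h$, and $V|_B$ has degree $2dkm$. Let $\eta$ and $\vartheta$ be the usual divisor classes on the symmetric product $B^{(\ell)}$, so that $\int\eta^{\ell-i}\vartheta^i=h!/(h-i)!$. By \cite[Ch.~VIII, Lem.~2.5]{ACGH}, a line bundle $G$ of degree $e$ on $B$ satisfies
\[
c(G^{[\ell]})=(1-\eta)^{\ell+h-1-e}\exp\frac{\vartheta}{1-\eta}.
\]
Put $q=b(\ell+h-1)-2dkm$. Then
\[
\int_{B^{(\ell)}}c(V^{[\ell]})=\int_{B^{(\ell)}}(1-\eta)^q\exp\frac{b\vartheta}{1-\eta}
\]
is the coefficient of $\eta^\ell$ in $(1-\eta)^q\bigl(1+\frac{b\eta}{1-\eta}\bigr)^h$. This series is \eqref{series}.
\end{proof}

\section{Proof of the main theorem}\label{sec2}

We first turn the intersection number into correspondences, and then choose the Mukai vectors.

\subsection{Transporting the cycle}

\begin{prop}\label{key}
In Set-up~\ref{setup}, suppose that $J_j(b)I(m)$ is prime to $p$ for some $1\le j<n$ and $m\ge1$. Then there is an $\epsilon j$-correspondence of degree prime to $p$.
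\end{prop}

\begin{proof}
We work over $\bC(X)$. Join the Gieseker chamber to the chamber of Lemma~\ref{BN} by a path crossing finitely many walls, each at a general point. We claim that for each chamber $\sigma$ along the path there are a proper scheme $T_\sigma$, a morphism $T_\sigma\to M_\sigma$ and a class $\alpha_\sigma\in\CH_{n-1}(T_\sigma)$ such that:
\begin{enumerate}
\item[(a)] $\deg(\beta_\sigma\cap\alpha_\sigma)=J_j(b)I(m)$;
\item[(b)] the object $E$ attached to any $F$-point of $T_\sigma$ satisfies $z(E)=j[x]$.
\end{enumerate}
In the Gieseker chamber this is Lemma~\ref{count} together with \eqref{start}.

Suppose that $(T_+,\alpha_+)$ is given on one side of a wall, and let $C$ be the cycle of Proposition~\ref{wall}. Set $T_-=T_+\times_{M_+}|C|$. Let $\alpha_-$ be the refined pull-back of $\alpha_+\times C$ along the diagonal of $M_+$ \cite[\S8.1]{Fu}. The image of $\alpha_-$ in $M_-$ is $C_*$ of the image of $\alpha_+$. So (a) follows from $C^*\beta_-=\beta_+$, and (b) follows from Proposition~\ref{wall}(2). This proves the claim.

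In the last chamber, apply the localized Thom--Porteous class \cite[\S14.4]{Fu} of $K^0\to K^1$ to $\alpha_\sigma$. We obtain a zero-cycle of degree $J_j(b)I(m)$, supported on the locus in $T_\sigma$ where this map is not injective. Some closed point of that locus therefore has a residue field $F$ whose degree over $\bC(X)$ is prime to $p$. By (b) and Lemma~\ref{BN}, there is $y\in X(F)$ with $\epsilon[y]=j[x]$.
\end{proof}

\subsection{The choice of vectors}

We use repeatedly that an integer-valued polynomial is continuous for the $p$-adic topology.

\begin{proof}[Proof of Theorem~\ref{D}]
Put $j=r^2$. Since $p\nmid r$, we can choose $c>0$ with $c^2d\equiv-1\pmod r$ and with $c$ divisible by a large power of $p$. Set $b=c^2d+1$. We take the power so large that $p^2\mid c$ and
\[
J_j(b)\equiv J_j(1)=1\pmod p .
\]

The vector $(r,cL,b/r)$ has square $-2$. Reflecting in it and then in $(1,0,1)$ gives
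\[
(0,0,1)\longmapsto(-r^2,-rcL,-c^2d)\longmapsto(c^2d,-rcL,r^2).
\]
Hence the vectors
\begin{equation}\label{vectors}
\delta=(b,cL,1),\qquad w=(-c^2d,\,rcL,\,-r^2)
\end{equation}
satisfy Set-up~\ref{setup} with $\epsilon=1$. One computes
\[
a=c(r+1),\qquad n=r^2+dc^2(r+1)^2,\qquad \ell=dc^2(r+1)^2,\qquad k=cu,
\]
where $u=r+dc^2(r+1)$ is prime to $p$.

Since $p\mid b-1$, the second factor of \eqref{series} is $1$ modulo $p$. Using $(-1)^\ell\binom{e}{\ell}=\binom{\ell-1-e}{\ell}$, we get
\[
I(m)\equiv\binom{G(m)}{\ell}\pmod p,\qquad G(m)=2dcum-dc^2(\ell+dm^2).
\]
After division by $2dc$, the equation $G(m)=\ell$ reads
\[
um-\frac{dc}{2}\,m^2=\frac{bc(r+1)^2}{2}.
\]
Here $u$ is a unit in $\bZ_p$ and $c/2\in p\bZ_p$. By Hensel's lemma there is a solution in $\bZ_p$. For a positive integer $m$ close enough to it, $I(m)\equiv\binom\ell\ell=1\pmod p$. Proposition~\ref{key} now gives the theorem.
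\end{proof}

\section{Some explicit examples}\label{sec3}

For a quartic $X\subset\bP^3$ the construction can be seen by hand. Take $\delta=-(1,0,1)$ and $w=(2,L,1)$, so that $n=3$ and $b=k=\epsilon=-1$. The Brill--Noether locus consists of the collinear triples, and $y$ is the fourth point on the line. Let $B\in|mL|$ be smooth. For $j=1$, Lemma~\ref{count} gives $6m(m-1)$, the number of secant lines of $B$ through $x$. For $j=2$ it gives $4m$, the number of tangent lines to $X$ at $x$ which meet $B$.

The next two examples give Theorem~\ref{B}.

\begin{prop}\label{examples}
\leavevmode
\begin{enumerate}
\item If $d\equiv1\pmod3$, there is a $2$-correspondence of degree prime to $3$.
\item If $d\equiv1\pmod8$, there is a $(-1)$-correspondence of odd degree.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Choose $t>0$ with $t\equiv1\pmod d$ and $3\mid t$. Take
\[
\delta=(d+1,L,1),\qquad w=(-d,tL,-t^2),\qquad j=2 .
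\]
The vector $w$ is obtained by tensoring the one in \eqref{vectors}, for $r=c=1$, with a power of $L$. So it is admissible of sign $1$. We have $n=t^2+d(t+1)^2$ and $k=b(t+1)-1$. Modulo $3$ this gives $b\equiv2$, $k\equiv1$ and $\ell\equiv2$. In particular $J_2(b)=b$ is prime to $3$.

Since
\[
(1-\eta)^{b-1}\bigl(1+(b-1)\eta\bigr)=1-\tbinom b2\eta^2+\cdots,
\]
the polynomial $I(m)$ has degree at most $\ell$. Its coefficient of $m^\ell$ is the coefficient of $\eta^\ell$ in $\exp\bigl(2dk\eta-d\binom b2\eta^2\bigr)$. The $\ell$-th finite difference of $I$ is therefore the constant
\[
\sum_{i\ge0}\binom{\ell}{2i}\frac{(2i)!}{i!}\,(2dk)^{\ell-2i}\Bigl(-d\tbinom b2\Bigr)^i .
\]
The terms with $i\ge2$ are divisible by $3$, and the other two add up to $-(2dk)^{\ell-2}$ modulo $3$. So some value $I(m)$ with $m\ge1$ is prime to $3$, and Proposition~\ref{key} applies.

(2) Take
\[
\delta=\bigl(2,3L,\tfrac{9d+1}2\bigr),\qquad w=(-1,0,0),\qquad j=1 .
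\]
The vector $w$ is the reflection of $(0,0,1)$ in $(1,0,1)$, so $\epsilon=-1$. Here $k=3$, and $\ell=(9d-1)/2$ is divisible by $4$. Formula \eqref{series} gives
\[
I(m)\equiv\binom{2\ell+2dm(m-3)}{\ell}\pmod 2 .
\]
Since $\ell/2d\in2\bZ_2$, Hensel's lemma gives a solution of $m(m-3)=-\ell/2d$ in $\bZ_2$. For positive integers $m$ close to it, $I(m)$ is odd. Again Proposition~\ref{key} applies.
\end{proof}

\section{Applications and questions}\label{sec4}

\subsection{The small diagonal}

Let $\pi=\Delta-o\times X-X\times o\in\CH^2(X\times X)$. This is a projector with integer coefficients. It kills $o$ and $[X]$, and it fixes divisors and zero-cycles of degree zero. A direct expansion gives
\[
\Gamma_X=(\pi^{\otimes3})_*\Delta_{123}.
\]
For every divisor $D$ we also have the integral relation \cite{BV}
\begin{equation}\label{divisor}
\Delta_*D=D\times o+o\times D .
\end{equation}
It holds for a rational curve by push-forward from $\bP^1\times\bP^1$, and rational curves generate $\Pic(X)$.

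For $\lambda=-1$ and a double cover of a rational surface, the next lemma is the calculation in \cite[\S4]{Mo}. That calculation follows \cite{Baz} and a suggestion of O.~Martin.

\begin{lem}\label{relation}
Let $X$ be a complex projective $K3$ surface with $\Pic(X)=\bZ L$. If $X$ has a $\lambda$-correspondence of degree $N$, then $N\lambda(\lambda-1)\,\Gamma_X=0$.
\end{lem}

\begin{proof}
Choose a smooth projective model $\Sigma$ of $F$ on which $x$ and $y$ define morphisms $f,g\colon\Sigma\to X$. Then $\deg f=N$. In $\CH^2(\Sigma\times X)$ put
\[
P=(f\times\id)^*\pi,\qquad Q=(g\times\id)^*\pi .
\]
By hypothesis there is $\zeta\in\CH_0(X)$ of degree zero such that $Q-\lambda P-\Sigma\times\zeta$ is supported over a curve in $\Sigma$. For a smooth connected curve $B$ we have $\Pic(B\times X)=\Pic(B)\oplus\bZ L$. So this difference has the form $D\times L+\zeta'\times X$, for a divisor $D$ and a zero-cycle $\zeta'$ on $\Sigma$. Applying $\pi$ to the second factor removes the last term:
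\[
Q=\lambda P+\Sigma\times\zeta+D\times L .
\]

Acting on a nonzero holomorphic two-form $\omega$, we get $g^*\omega=\lambda f^*\omega$. Thus $g$ is dominant and $f^*L\cdot g^*L>0$. Acting on a point $s\in\Sigma$, we get
\[
g(s)-o=\lambda\bigl(f(s)-o\bigr)+\zeta\qquad\text{in }\CH_0(X).
\]
Taking $s\in f^{-1}(R)\cap g^{-1}(R)$ shows that $\zeta=0$, so
\begin{equation}\label{QP}
Q=\lambda P+D\times L .
\end{equation}

The group $\CH_0(X)$ is torsion-free \cite{Ro}. Hence $f(s)$ has class $o$ for every $s\in f^{-1}(R)\cup g^{-1}(R)$. The class $g^*o$ is supported on this union. So is $(2dD)^2$, because \eqref{QP} gives $2dD=g^*L-\lambda f^*L$. Using torsion-freeness once more, we obtain
\begin{equation}\label{multiples}
f_*g^*o\in\bZ o,\qquad f_*(D^2)\in\bZ o .
\end{equation}

Let $\Theta\in\CH^4(X^3)$ be the push-forward of $P_1Q_2Q_3$ from $\Sigma\times X^3$, where subscripts indicate the factor of $X^3$. We compute $\Theta$ in two ways.

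First, $\Theta=(\pi^{\otimes3})_*(f,g,g)_*[\Sigma]$. The graph of $g$ has class $Q+\Sigma\times o+g^*o\times X$. By \eqref{QP} and \eqref{multiples}, the cycle $(f,g)_*[\Sigma]$ is $\lambda N\Delta$ plus a combination of $L\times L$, $X\times o$ and $o\times X$. Push it forward by $(x_1,x_2)\mapsto(x_1,x_2,x_2)$. By \eqref{divisor}, the last three cycles become sums of products with a factor $o$, and $\pi^{\otimes3}$ kills these. Hence
\[
\Theta=\lambda N\,\Gamma_X .
\]

Second, substitute \eqref{QP} for $Q_2$ and $Q_3$. The term $\lambda^2P_1P_2P_3$ contributes $\lambda^2N\,\Gamma_X$. The two terms linear in $D$ contain the factor $(\pi^{\otimes2})_*\Delta_*f_*D$, which vanishes by \eqref{divisor}. The remaining term is $\pi_*f_*(D^2)\times L\times L$, which vanishes by \eqref{multiples}. So $\Theta=\lambda^2N\,\Gamma_X$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
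Suppose first that $X$ is complex, with $\Pic(X)=\bZ L$ and $L^2=2d$. Fix a prime $p$. Choose an integer $e$ prime to $6dp$ such that
\[
e\equiv3\pmod 8\ \text{ if }p=2,\qquad e\equiv2\pmod 9\ \text{ if }p=3,\qquad e\equiv2\pmod p\ \text{ if }p\ge5 .
\]
The quadratic character of $\bQ(\sqrt{-d})$ is odd, so it takes the value $1$ at one of $\pm e$. By Dirichlet's theorem there is a prime $r\equiv\pm e\pmod{72dp}$ such that $-d$ is a square modulo $r$. Then $r^2-1$ and $24$ have the same $p$-adic valuation.

By Theorem~\ref{D} and Lemma~\ref{relation}, $Nr^2(r^2-1)\,\Gamma_X=0$ for some $N$ prime to $p$. So the $p$-part of the order of $\Gamma_X$ divides $24$. As $p$ was arbitrary, $24\,\Gamma_X=0$.

Chow groups inject under extension of an algebraically closed ground field. The result therefore holds in Picard rank one over every algebraically closed field of characteristic zero.

Now let $X$ be arbitrary, and choose a primitive ample class $L$. The pair $(X,L)$ is a specialization of the geometric generic polarized $K3$ surface of the same degree in characteristic zero. In positive characteristic this is Deligne's lifting theorem; see \cite[Ch.~9, \S5]{Hu16}. Rational curves specialize to unions of rational curves. So the specialization homomorphism \cite[\S20.3]{Fu} preserves $o$ and $\Gamma$, and $24\,\Gamma_X=0$.

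The second form of the statement follows from $c_2(X)=24o$ \cite{BV}, which also specializes, and from $\Delta^2=\Delta_*c_2(X)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Let $D$ be the given divisor. Adding $24$ times a sufficiently ample class makes $D$ ample and preserves $D^2$ modulo $48$. Write $D=tL$ with $L$ primitive and $L^2=2d$. In case (1) we have $t^2d\equiv1\pmod3$, so $d\equiv1\pmod3$. In case (2) we get $d\equiv1\pmod8$ in the same way.

By specialization we may assume that $X$ is complex with $\Pic(X)=\bZ L$. Apply Proposition~\ref{examples} and Lemma~\ref{relation}. In case (1) the order of $\Gamma_X$ is prime to $3$, and in case (2) it is not divisible by $4$. Since the order divides $24$, the theorem follows.
\end{proof}

\noindent{\bf Question.} Is $\Gamma_X\ne0$ for some $K3$ surface? Is its order divisible by $3$ for a very general quartic?

\subsection{Powers of $X$}

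\begin{proof}[Proof of Corollary~\ref{C}]
We follow the reduction in \cite{Vo08}, keeping integer coefficients. The ring in question is generated by the classes $o_i$, $D_i$ and $\pi_{ij}$, where $D$ runs over a basis of $\Pic(X)$. By \cite{BV} and \eqref{divisor}, for distinct $i,j,k$ we have
\begin{gather*}
D_iD'_i=(D\cdot D')\,o_i,\qquad D_io_i=o_i^2=\pi_{ij}o_j=0,\qquad \pi_{ij}D_j=D_io_j,\\
\pi_{ij}^2=22\,o_io_j,\qquad \pi_{ij}\pi_{jk}=\pi_{ik}\,o_j+\pr_{ijk}^*\Gamma_X .
\end{gather*}
So modulo the ideal generated by the classes $\pr_{ijk}^*\Gamma_X$, the ring is spanned by the monomials in which no index is repeated. For $m\le2t+1$ these monomials are linearly independent in cohomology \cite[\S2]{Vo08}, \cite{Yin}. A cohomologically trivial element therefore lies in that ideal, which is killed by $24$.
\end{proof}

\noindent{\bf Problem.} For given $d$ and $\lambda$, determine the greatest common divisor of the degrees of all $\lambda$-correspondences on a very general $K3$ surface of degree $2d$.

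\end{document}
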